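\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\SSS}{\mathcal S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\zar}[1]{\overline{#1}^{\,\mathrm{Zar}}}
\renewcommand{\Re}{\operatorname{Re}}
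\renewcommand{\Im}{\operatorname{Im}}

\title{The Ax--Schanuel theorem for B\"ottcher coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a non-exceptional complex polynomial and let $\Psi_f$ be its B\"ottcher coordinate. We prove the Ax--Schanuel conjecture for $\Psi_f$ formulated by Saleh. The result holds for all analytic subsets of the graph and requires no hypothesis on the Julia set. It follows that the Ax--Lindemann--Weierstrass theorem for $\Psi_f$, previously known for disconnected Julia sets, and the dynamical classification of bialgebraic sets, previously known under a topological condition, hold for every non-exceptional polynomial.
\end{abstract}
\maketitle

\section{Introduction}
Let $f\in\C[z]$ have degree $d\ge2$. B\"ottcher's theorem provides a univalent map $\Psi_f$ on a disk $\D_R$, with $R\le1$ maximal, such that
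\[
\Psi_f(0)=\infty,\qquad \Psi_f(x^d)=f(\Psi_f(x)).
\]
One has $R=1$ exactly when the Julia set $J_f$ is connected. The polynomial $f$ is \emph{exceptional} if it is affine conjugate to $z^d$ or to plus or minus a Chebyshev polynomial. For all other $f$, Becker and Bergweiler \cite{BB} proved that $\Psi_f$ is transcendental. This paper determines when the functions $x_1,\dots,x_n,\Psi_f(x_1),\dots,\Psi_f(x_n)$ can satisfy more algebraic relations than expected, for arbitrary analytic functions $x_i$. Geometrically, we study analytic subsets of the graph
\[
\Gamma_n=\{(x,y)\in(\D_R\setminus\{0\})^n\times\C^n:\ y_i=\Psi_f(x_i)\text{ for all }i\}.
\]

The dynamics produces such relations. Following Saleh \cite{Sal}, call a subvariety of $\C^n$ \emph{$f$-special} if some of the coordinates are constant on it and its projection to the other coordinates is preperiodic under the coordinatewise action of $f$. A branch $X$ of an algebraic variety, contained in $(\D_R\setminus\{0\})^n$, is \emph{$f$-bialgebraic} if the Zariski closure of its coordinatewise image $\Psi_f(X)$ has dimension $\dim X$. The main theorem of \cite{Sal} says that bialgebraic branches come from $f$-special varieties, provided that $J_f$ is disconnected or has a non-degenerate locally connected model. Saleh conjectured that this proviso is unnecessary, and he proposed two stronger statements, of Ax--Lindemann--Weierstrass and of Ax--Schanuel type \cite[Conjectures 1.10 and 1.12]{Sal}. We prove the strongest of these.

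\begin{theorem}\label{thm:main}
Let $f$ be a non-exceptional polynomial of degree $d\ge2$, and let $Z\subset\Gamma_n$ be a connected complex submanifold. Then $y(Z)$ lies in an irreducible $f$-special subvariety $S\subset\C^n$ such that
\[
\dim\zar Z\ \ge\ \dim Z+\dim S.
\]
In particular, if no proper $f$-special subvariety contains $y(Z)$, then $\dim\zar Z\ge\dim Z+n$.
\end{theorem}

\begin{remark}
The last assertion is \cite[Conjecture 1.12]{Sal}; for a singular analytic set one applies it to the regular part. It was known when $J_f$ is disconnected and, in addition, $x(Z)$ is a branch of an algebraic variety \cite[Theorem 1.15]{Sal}. The inequality is sharp: it is an equality whenever $x(Z)$ is such a branch.
\end{remark}

The first consequence is \cite[Conjecture 1.10]{Sal}, which was known for disconnected Julia sets.

\begin{corollary}\label{cor:ALW}
Let $f$ be non-exceptional and let $X\subset(\D_R\setminus\{0\})^n$ be a branch of an irreducible algebraic variety. Then $\zar{\Psi_f(X)}$ is $f$-special.
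\end{corollary}

The second is \cite[Theorem 1.1]{Sal} with its topological hypotheses removed. It covers, for instance, the quadratic polynomials with a Cremer fixed point.

\begin{corollary}\label{cor:bialg}
Let $f$ and $X$ be as in Corollary~\ref{cor:ALW}. Then $X$ is $f$-bialgebraic if and only if $\Psi_f(X)$ lies in an irreducible $f$-special variety of dimension $\dim X$. That variety is then the Zariski closure of $\Psi_f(X)$.
\end{corollary}

\subsection{Related dynamical transcendence results}
Besides \cite{Sal}, the closest results concern curves $X$ that are cosets of subtori. Schmidt \cite[Lemmas 5.9 and 6.11]{Sch} treated the lines $x_2=\theta x_1$ with $|\theta|=1$. Saleh and Yap \cite[Theorem 3.1]{SY} treated algebraic relations between $\Psi_f(\theta z^i)$ and $\Psi_g(z^j)$, where $g$ may be a second polynomial. Relations between B\"ottcher coordinates of different maps are also studied in \cite{Ngu,Pak}, and relations between their values in \cite{Xie}. Our theorem concerns a single polynomial and does not include derivatives of $\Psi_f$. The proof for connected Julia sets in \cite{Sal} goes through local symmetries of $J_f$, for which see \cite{DFG,JX}. We use neither these rigidity theorems nor the results of \cite{Sal}.

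\subsection{Proof strategy for Theorem~\ref{thm:main}}
A counterexample with $n$ minimal is a curve. We continue it to a closed analytic curve $\CC$; when $J_f$ is disconnected, this requires dividing by a torus, which we find by Ax's argument with closed forms \cite{Ax}. We then follow $\CC$ to a typical boundary point at which a minimal set $I$ of the coordinates $y_i$ reaches $J_f$. The central step is a boundary Harnack inequality, Proposition~\ref{prop:harnack}. It shows that these coordinates approach $J_f$ at comparable rates, as measured by the Green function. Consequently a part of $\CC$ is a finite branched cover of a simple plane domain, although $\CC$ was not assumed to be algebraic.

If $J_f$ is connected, the coordinates then have angular derivatives, and the excess of algebraic relations yields a linear relation among $1$ and the functions $\Psi_f'(x_i)$, $i\in I$. We exclude it by finding points at which no two terms have comparable size. This is modelled on Borel's theorem on sums of units. It uses Makarov's law of the iterated logarithm and a coboundary dichotomy in the spirit of Zdunik \cite{Zdu}. Only almost everywhere boundary values enter, so the topology of $J_f$ plays no role.

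If $J_f$ is disconnected, we match the critical points of the Green function in the different coordinates. This shows that the $x_i$, $i\in I$, lie on a torsion coset, and rotations by roots of unity then reduce the linear relation to two terms. Escaping critical points are also the source of rigidity in \cite{Sch,Sal}, where they act through monodromy.

Both cases end with an algebraicity criterion, Proposition~\ref{prop:criterion}. Its proof combines the count of univalent inverse branches from \cite{FLM,Lyu} with a classical auxiliary polynomial argument; compare the criteria in \cite{Xie}.

\subsection{Notations and conventions}
We conjugate $f$ so that it is monic and $\Psi=\Psi_f$ satisfies $\Psi(x)=1/x+O(1)$. We put $\Phi=\Psi^{-1}$ and $e(u)=\exp(2\pi\ii u)$. The letter $F$ denotes the coordinatewise action of $f$ on any affine space, and a \emph{preperiodic curve} is an irreducible $F$-preperiodic curve in $\C^2$. The upper half-plane is $\HH$. For $I\subset\{1,\dots,n\}$ we write $y_I=(y_i)_{i\in I}$ and $\pi_I(x,y)=(x_I,y_I)$. Function theory on a singular curve takes place on its normalization. Boundary limits are non-tangential unless stated otherwise.

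\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects background, and Section~\ref{sec:criterion} proves the algebraicity criterion. Sections~\ref{sec:reductions} and~\ref{sec:boundary} describe a minimal counterexample and its boundary. Sections~\ref{sec:derivative} and~\ref{sec:connected} treat connected Julia sets, and Section~\ref{sec:disconnected} treats disconnected ones. Section~\ref{sec:end} deduces the statements above.

\section{B\"ottcher coordinates and boundary values}\label{sec:prelim}
Let $K$ be the filled Julia set and $\Omega=\C\setminus K$. Let $G$ be the Green function and $\mu$ the harmonic measure of $\Omega$ at infinity. The function $G$ is continuous, so $\Omega$ is regular for the Dirichlet problem. The measure $\mu$ has no atoms, and $f^*\mu=d\cdot\mu$. The holomorphic form $\omega=-2\partial G$ on $\Omega$ equals $\dd\Phi/\Phi$ near infinity and satisfies $f^*\omega=d\cdot\omega$. Hence its periods lie in $2\pi\ii\,\Z[1/d]$, and its zeros are the points of $\Omega$ whose forward orbit contains a critical point.

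For all but countably many $\theta$, the map $\Psi$ continues along the radius $re(\theta)$, $0<r<1$, with non-zero derivative. The resulting external rays are disjoint, almost all of them land, and the landing points are distributed according to $\mu$.

\begin{fact}[{\cite[Theorem 6.24]{MS}}]\label{fact:MS}
If $f$ is non-exceptional, there are only countably many preperiodic curves.
\end{fact}

\begin{fact}[{\cite[Section 5]{QY}, \cite{KS}}]\label{fact:QY}
Every component of $K$ that is not eventually periodic is a point.
\end{fact}

If $K$ is disconnected, then $f$ has degree at most $d-1$ on each component $K'$. Thus $\mu(f^k(K'))\ge(\frac d{d-1})^k\mu(K')$ for all $k$, so $\mu(K')=0$. By Fact~\ref{fact:QY}, $\mu$-almost every point is then a component of $K$.

\begin{definition}
Let $E\subset\partial\HH$ have positive measure. A \emph{sawtooth domain over $E$} is a simply connected domain $\SSS\subset\HH$ that contains truncated cones of every aperture at each point of $E$. The same definition applies in $\D$.
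\end{definition}

An open set containing some truncated cone at each point of $E$ contains a sawtooth domain over a subset of $E$. To see this, take the union of cones of one fixed shape over a small compact subset of $E$, and keep the density points of that subset.

\begin{fact}[Fatou, Privalov, Lindel\"of; see \cite{GM,Pom}]\label{fact:FP}
Let $g$ be holomorphic on a sawtooth domain over $E$.
\begin{enumerate}[(a)]
\item If $g$ is bounded in a truncated cone at each point of $E$, it has a limit at almost every point of $E$.
\item If $g$ has limit $0$ on a subset of $E$ of positive measure, then $g\equiv0$.
\end{enumerate}
Moreover, if a bounded holomorphic function on a half-disk has a limit along a path ending at an interior point of the diameter, it has the same non-tangential limit there.
\end{fact}

The next lemma is a form of L\"owner's lemma.

\begin{lemma}\label{lem:lowner}
Let $g$ be a holomorphic map from a sawtooth domain over $E$ to $\HH$ or to $\Omega$, and let $X$ be a boundary set of the target of harmonic measure zero. The points of $E$ at which $g$ has a limit in $X$ form a null set.
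\end{lemma}
\begin{proof}
Summing the harmonic measures of small neighborhoods of $X$ gives a positive harmonic function $v$ that tends to $+\infty$ at each point of $X$. Apply Fact~\ref{fact:FP}(b) to a holomorphic function of modulus $\exp(-v\circ g)$.
\end{proof}

\begin{lemma}\label{lem:disc}
Let $Y$ be a bounded analytic curve in an affine space, and let $\varphi\colon Y\to U$ be a finite branched covering of a plane domain. Then the branch values are zeros of a non-zero bounded holomorphic function on $U$.
\end{lemma}
\begin{proof}
Take the discriminant of a linear form that separates the points of a general fiber.
\end{proof}

For a disk $\Delta$ with real center, $\Delta^+$ and $\Delta^-$ denote its open upper and lower halves.

\begin{lemma}\label{lem:trim}
Let $O$ be an open subset of a Riemann surface, let $\varphi$ be holomorphic and nowhere locally constant near $\overline O$, and let $U\subset\C$ be open. Suppose that $\partial O\cap\varphi^{-1}(U)$ is relatively compact, and that $\overline O\cap\varphi^{-1}(X)$ is compact for every compact $X\subset U\setminus\R$. Then there is a compact set $\Sigma$ with the following property, where $O'=O\setminus\Sigma$. All but finitely many real numbers are centers of disks $\Delta$ with $\varphi(\partial O')\cap\Delta\cap U=\emptyset$. For such a disk, $\varphi|_{O'}$ is a finite branched covering, possibly empty, over each half $\Delta^\pm$ contained in $U$.
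\end{lemma}
\begin{proof}
Cover the closure of $\partial O\cap\varphi^{-1}(U)$ by finitely many small open disks, each mapped properly onto a round disk. Let $\Sigma$ be the union of their closures. Then $\varphi(\partial O')\cap U$ lies in finitely many circles, and these meet $\R$ in a finite set. Over a half-disk in $U$ that avoids the circles, $\varphi|_{O'}$ is proper.
\end{proof}

\section{An algebraicity criterion}\label{sec:criterion}
In this section exceptional polynomials are allowed.

\begin{proposition}\label{prop:criterion}
Let $f_1,f_2$ be monic polynomials of degree $d$, let $\zeta_1,\zeta_2$ be roots of unity, and let $a_1,a_2$ be positive integers. Put
\[
\gamma(t)=(y_1(t),y_2(t))=\bigl(\Psi_{f_1}(\zeta_1t^{a_1}),\Psi_{f_2}(\zeta_2t^{a_2})\bigr).
\]
Suppose that $Q=\dd y_1/\dd y_2$, continued along the radius $re(\theta)$, has a finite non-zero limit as $r\to1$ for all $\theta$ in a set $E$ of positive measure. Then $\gamma$ lies on an $(f_1,f_2)$-preperiodic algebraic curve.
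\end{proposition}
\begin{proof}
Applying $(f_1^k,f_2^k)$ replaces $\zeta_i$ by $\zeta_i^{d^k}$. It multiplies $Q$ by $(f_1^k)'(y_1)/(f_2^k)'(y_2)$, which has a finite non-zero limit on almost every radius. After doing so and passing to iterates, we may assume $(f_1,f_2)(\gamma(t))=\gamma(t^d)$. It then suffices to find a non-zero polynomial vanishing on $\gamma$.

\textbf{Step 1.} We show that $\gamma$ extends analytically across a landing point. By Egorov's theorem we may assume that $Q$ converges uniformly on $E$, with limits bounded away from $0$ and $\infty$. Choose $l$ with $(a_1+a_2)d^{1-l}<|E|/2$. The proportion of the $d^k$ solutions of $d^k\theta=\theta_0$ that lie in $E$ has mean $|E|$ as a function of $\theta_0$. By Fatou's lemma, for a set of $\theta_0$ of positive measure this proportion exceeds $|E|/2$ for infinitely many $k$. Fix such a $\theta_0$ for which $\gamma$ continues with non-zero derivatives along all these radii, and for which $\gamma(re(\theta_0))$ tends to a point $(w_1,w_2)$ with $w_i$ not a critical value of $f_i^l$. Let $\Delta_i$ be a disk about $w_i$ free of such values.

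Let $N_k$ be the number of univalent branches of $f_i^{-k}$ on $\Delta_i$. Their images are disjoint, so $N_{k+1}\ge d(N_k-d+1)$. Since $N_l=d^l$, we get $N_k\ge(1-d^{1-l})d^k$. Each solution $\theta$ of $d^k\theta=\theta_0$ determines a lift $y_i(r^{1/d^k}e(\theta))$ of the ray $y_i(re(\theta_0))$, and each lift arises at most $a_i$ times. Hence for infinitely many $k$ there are $\theta_k\in E$ and univalent branches $g_{i,k}$ on $\Delta_i$ with
\[
g_{i,k}\bigl(y_i(re(\theta_0))\bigr)=y_i\bigl(r^{1/d^k}e(\theta_k)\bigr)\qquad(i=1,2,\ r\ge r_0).
\]
On this part of the ray, $Q\,g_{1,k}'(y_1)/g_{2,k}'(y_2)=Q(r^{1/d^k}e(\theta_k))$. The right side is asymptotically independent of $r$. By Koebe's theorem, the maps $(g_{i,k}-g_{i,k}(w_i))/g_{i,k}'(w_i)$ converge along a subsequence to univalent maps $g_i$. Thus $Q\,g_1'(y_1)/g_2'(y_2)$ is a constant $A\ne0$, and $g_1(y_1)=Ag_2(y_2)$. So $y_1=H(y_2)$ on the tail of the ray, with $H$ holomorphic near a closed disk $\overline{D}(w_2,2\rho)$.

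\textbf{Step 2.} For large $N$, linear algebra gives a non-zero polynomial $P$, of degree at most $N$ in each variable, with $P(\gamma(t))=O(|t|^{N^2/2})$ as $t\to0$. Put $q_k(y)=P(f_1^k(H(y)),f_2^k(y))$. Below, $C$ and $c$ are positive constants independent of $N$ and $k$. On $D(w_2,2\rho)$ we have $\log|q_k|\le CNd^k+O_N(1)$. On a fixed small disk in $D(w_2,\rho)$ centered on the ray, $(H(y),y)=\gamma(t)$ with $|t|$ bounded away from $1$. There $q_k=P(\gamma(t^{d^k}))$, so $\log|q_k|\le-cN^2d^k+O_N(1)$. By the two-constants theorem, if $N$ is large then $q_k\to0$ uniformly on $D(w_2,\rho)$.

Suppose $P\circ\gamma\not\equiv0$, and choose a small circle $|t|=s$ on which it has no zero. The point $y_2(s^{1/d^k}e(\theta_0))$ tends to $w_2$, and the value of $q_k$ there is $P(\gamma(se(d^k\theta_0)))$. This is bounded away from zero, a contradiction.
\end{proof}

\section{Reductions to a closed analytic curve}\label{sec:reductions}
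From now on $f$ is non-exceptional. On $\U^n$, where $\U=\C^*\times\Omega$, consider the closed holomorphic forms
\[
\alpha_i=\frac{\dd x_i}{x_i}-y_i^*\omega,\qquad \alpha=(\alpha_1,\dots,\alpha_n).
\]
A connected submanifold on which $\alpha=0$ is \emph{horizontal}; the map $y$ is an immersion on it. A tuple of holomorphic functions $(y_i)$ is \emph{free} if no $y_i$ is constant and no pair $(y_i,y_j)$, $i\ne j$, takes its values in a preperiodic curve. Theorem~\ref{thm:main} will follow from the next statement.

\begin{theorem}\label{thm:horizontal}
If $Z\subset\U^n$ is horizontal and $y$ is free on $Z$, then $\dim\zar Z\ge n+\dim Z$.
\end{theorem}

For $n=1$ this is the transcendence of $\Psi$ \cite{BB}, since locally $x^{d^k}$ is a constant multiple of $\Phi(f^k(y))$. \emph{Until the end of Section~\ref{sec:disconnected} we suppose that Theorem~\ref{thm:horizontal} fails, and that $n\ge2$ is the least integer for which it does.} Zariski closures are taken in $(\C^*)^n\times\C^n$.

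\begin{lemma}\label{lem:curve}
Every counterexample in $\U^n$ has dimension one.
\end{lemma}
\begin{proof}
Let $Z$ be one of dimension $m\ge2$, with Zariski closure $V$. The set $I=\{j:\dd y_j\wedge\dd y_1\equiv0\text{ on }Z\}$ is non-empty and proper, so $\dim\pi_I(V)\ge|I|+1$. Take $q\in Z$ outside a suitable countable union of proper analytic subsets, using Fact~\ref{fact:MS}. The germ of $Z\cap\{y_1=y_1(q)\}$ at $q$ is then horizontal of dimension $m-1$. It lies in a fiber of $\pi_I|_V$ of generic dimension, and $y_{I^c}$ is free on it. By minimality that fiber has dimension at least $|I^c|+m-1$. Hence $\dim V\ge n+m$, a contradiction.
\end{proof}

Fix a counterexample $Z$ and put $V=\zar Z$. Then
\begin{equation}\label{eq:dims}
\dim V\le n,\qquad \dim\pi_I(V)\ge|I|+1\quad\text{for }\emptyset\ne I\subsetneq\{1,\dots,n\}.
\end{equation}
Let $V^\circ$ be the Zariski open subset where $V$ is smooth and every $\pi_I$ has its generic rank.

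\begin{lemma}\label{lem:fibers}
Let $I\neq\emptyset$. Let $W\subset V^\circ$ be an irreducible analytic germ at a point $p$, such that $y_j(p)\in\Omega$ and $\alpha_j|_W=0$ for all $j\notin I$.
\begin{enumerate}[(a)]
\item If $\pi_I$ is constant on $W$ and no pair $(y_i(p),y_j(p))$, $i\ne j$, lies on a preperiodic curve, then $W$ is a point.
\item If $y_{I^c}$ is free on $W$, then $\dim W\le|I|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise let $I'\subset I^c$ be the non-empty set of $j$ with $y_j$ non-constant on $W$. Then $y_{I'}$ is free, so $\dim\zar W\ge|I'|+1$ by minimality. But $W$ lies in a fiber of $\pi_{I'^c}$, which has dimension at most $|I'|-1$ at $p$ by \eqref{eq:dims}.

(b) We may assume $I^c\ne\emptyset$. If $\pi_{I^c}$ has generic rank $s$ on $W$, then $\dim\pi_{I^c}(V)\ge|I^c|+s$ by minimality. So its fibers in $V^\circ$ have dimension at most $|I|-s$.
\end{proof}

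The torus $(\C^*)^n$ acts on the coordinates $x$ and preserves $\alpha$. We identify its Lie algebra with $\C^n$.

\begin{proposition}\label{prop:closed}
There is a decomposition $(\C^*)^n=T\times T'$ into subtori such that $T$ preserves $V$ and the following holds. Let $\ft$ be the Lie algebra of $T$, and let $V'=V\cap(T'\times\C^n)$. Then there is an irreducible closed analytic curve $\CC\subset V'\cap\U^n$, Zariski dense in $V'$, on which $y$ is free and $\alpha$ takes its values in $\ft$. If $J_f$ is connected, then after rescaling the $x_i$ we can take $T$ trivial and $\CC\subset\Gamma_n$.
\end{proposition}
\begin{proof}
If $J_f$ is connected, rescale so that $Z\subset\Gamma_n$. Since $\Gamma_n$ is closed in $\U^n$, we can take for $\CC$ a component of $V\cap\Gamma_n$ containing $Z$. It is a curve by Lemma~\ref{lem:curve}.

In general, let $A$ be the smallest closed analytic subset of $V\cap\U^n$ containing $Z$. It is irreducible; let $\widetilde A\to A$ be a resolution. By minimality of $A$, a meromorphic function on $\widetilde A$ that is constant on an open part of $Z$ is constant. We may shrink $Z$ so that along it $A$ is smooth and both $\alpha$ and $\dd y$ have their generic ranks on $A$, say $r$ and $s$. The leaf of $\ker\alpha$ containing $Z$ is a counterexample, so $\dim A=r+1$ by Lemma~\ref{lem:curve}.

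Choose $r$ of the $\alpha_i$ that are independent near a point of $Z$, and express the others in terms of them. The coefficients are meromorphic on $\widetilde A$. They are constant on leaves because the forms are closed, so they are constant. Thus $\alpha$ takes its values in an $r$-dimensional subspace $\ft\subset\C^n$. The periods of $\alpha$ on $\widetilde A$ lie in $2\pi\ii\,\Q^n$, so they span a subspace $\ft_0\subset\ft$ defined over $\Q$. Modulo $\ft_0$, the integral $\int\alpha$ is holomorphic on $\widetilde A$ and constant on $Z$, hence constant. Therefore $\ft=\ft_0$, and $T=\exp\ft$ is a subtorus.

Normalize $\int\alpha$ to vanish on $Z$. The map $(x,y)\mapsto(\exp(-\int\alpha)\,x,y)$ sends a small open part of $A$ onto a horizontal manifold $Z^+\subset T\cdot V$ of dimension $s$, containing a part of $Z$. The local fibers of $y|_A$ have dimension $r+1-s$ and lie in $T$-orbits. Since $Z$ is Zariski dense in $V$, a general $T$-orbit meeting $V$ does so in dimension at least $r+1-s$. Hence
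\[
\dim\zar{T\cdot V}\le n+r-(r+1-s)<n+s.
\]
So $Z^+$ is a counterexample and $s=1$. The local fibers of $y|_A$ are therefore open in $T$-orbits. It follows that $A$ and $V$ are $T$-invariant. Choose a complement $T'$ and put $\CC=A\cap V'$.
\end{proof}

Note that $V\cong T\times V'$ and that $V^\circ$ is $T$-invariant. Let $P_1,P_2,\dots$ be a list of polynomials consisting of the equations of all preperiodic curves in all pairs $(y_i,y_j)$, together with one polynomial that vanishes on $V'\setminus V^\circ$ but not on $V'$. None of them vanishes identically on $\CC$. A point of $V'$ is \emph{generic} if no $P_m$ vanishes there.

\section{The boundary of a minimal counterexample}\label{sec:boundary}
Let $\overline\CC$ be the closure of $\CC$ in $V'$ and put $\partial\CC=\overline\CC\setminus\CC$. The \emph{type} of $p\in\partial\CC$ is the non-empty set $\{i:y_i(p)\in K\}$. The functions $h_i=G(y_i)$ are positive and harmonic on $\CC$. Fix a basis $m_1,m_2,\dots$ of the lattice $\ft^\perp\cap\Z^n$. Since $\langle m_k,\alpha\rangle=0$ on $\CC$,
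\begin{equation}\label{eq:modulus}
\textstyle\sum_i m_{ki}\,(\log|x_i|+h_i)\quad\text{is constant on }\overline\CC.
\end{equation}

Let $\nu\colon\D\to\CC$ be the universal covering of the normalization. On $T'$, each $x_i$ is a monomial in the $x^{m_k}$. By \eqref{eq:modulus} and the bound $\log^+|y_i|\le h_i+C$, the functions $x_i^{\pm1}\circ\nu$ and $y_i\circ\nu$ belong to the Nevanlinna class. So does each $P_m\circ\nu$. Hence for almost every $\zeta\in\partial\D$, the map $\nu$ has a limit $\nu^*(\zeta)\in V'$, and this limit is generic. It lies in $\partial\CC$, since a path converging in $\CC$ lifts to a path converging in $\D$.

\begin{lemma}\label{lem:MP}
Let $B\Subset V'$ be open, and let $g$ be subharmonic and bounded above on $\CC\cap B$. Suppose that $\limsup g\le0$ at every point of $\CC\cap\partial B$, and along almost every radius with $\nu^*(\zeta)\in\overline B$. Then $g\le0$.
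\end{lemma}
\begin{proof}
Extend $g^+\circ\nu$ by zero. The result is a bounded subharmonic function on $\D$ with radial limit zero almost everywhere.
\end{proof}

Let $p\in\partial\CC$ be generic of type $I$. Near $p$ in $V'$ define
\[
h=\sum_{i\in I}h_i,\qquad \ell_i=\log\frac{x_i}{x_i(p)}\ \ (i\in I),\qquad \ell_j=\int_p\alpha_j\ \ (j\notin I),\qquad L_k=\langle m_k,\ell\rangle .
\]
The map $L=(L_k)$ is holomorphic near $p$. On $\CC$ we have, using \eqref{eq:modulus},
\begin{equation}\label{eq:L}
\dd L_k=\sum_{i\in I}m_{ki}\,y_i^*\omega,\qquad \Re L_k=-\sum_{i\in I}m_{ki}h_i .
\end{equation}
Fix $C_0$ such that $2|\Re L|^2\le C_0h$ on $\overline\CC$ near $p$.

\begin{lemma}\label{lem:finite}
The point $p$ is isolated in its fiber under $\Pi=(y_I,L)$.
\end{lemma}
\begin{proof}
On a curve germ through $p$ in the fiber, $\ell$ takes its values in $\ft$. Replacing $x$ by $\exp(-\ell)x$ gives a curve germ in $V\cong T\times V'$ through $p$. On it $\pi_I$ is constant and $\alpha_j=0$ for $j\notin I$. This contradicts Lemma~\ref{lem:fibers}(a).
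\end{proof}

Thus, after restricting $\Pi$ to a neighborhood of $p$, the preimages of small neighborhoods of $\Pi(p)$ form a basis at $p$, and $\Pi$ is proper on them. All neighborhoods of $p$ below are taken so small that their closures lie in $V^\circ$ and in the domain of $\ell$, and that $h<1$ there.

\begin{lemma}\label{lem:support}
Every neighborhood of a generic point $p\in\partial\CC$ contains $\nu^*(\zeta)$ for a set of $\zeta$ of positive measure.
\end{lemma}
\begin{proof}
Let $B=\{|\Pi-\Pi(p)|<\rho\}$. For $i\in I$, let $v_i$ solve the Dirichlet problem on $\{0<G<1\}$ with boundary values $|y-y_i(p)|^2$. By subharmonicity $v_i\ge|y-y_i(p)|^2$, and by regularity $v_i\to0$ at $y_i(p)$. The function
\[
v=\sum_{i\in I}v_i(y_i)+C_0h-\Re\sum_kL_k^2
\]
is harmonic on $\CC$ near $p$, is at least $|\Pi-\Pi(p)|^2$, and tends to $0$ at $p$. If almost no radius had its limit in $\overline B$, Lemma~\ref{lem:MP} would give $\rho^2-v\le0$ on $\CC\cap B$. This is false near $p$.
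\end{proof}

From now on, \emph{fix $I$ minimal under inclusion among the types of $\nu^*(\zeta)$ that occur with positive measure}, and renumber so that $1\in I$. Types can only decrease near a given point. By Lemma~\ref{lem:support}, no boundary point of type strictly contained in $I$ is generic. Such points may nevertheless accumulate at points of type $I$. The next proposition controls them.

\begin{proposition}\label{prop:harnack}
Let $p\in\partial\CC$ be generic of type $I$. Let $B_0\Supset B_1\Supset\cdots$ be small neighborhoods of $p$ with $P_m\ne0$ on $\overline B_m$ for $m\ge1$. Let $\eta_0,\eta_1,\dots$ be any positive numbers. Then there are $M\ge1$ and $C>0$ with the following property. If $v_0,\dots,v_M$ are non-negative harmonic functions near $\CC\cap\overline B_0$, with $v_m\ge1$ on $\CC\cap\partial B_m$, then
\[
h\le C\min_{i\in I}h_i+\sum_{m=0}^M\eta_mv_m\qquad\text{on }\CC\cap\overline B_M .
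\]
\end{proposition}
\begin{proof}
Scale the $P_m$ so that $|P_m|\le1$ on $\overline B_0$. Choose $C_m>0$ with $\log|P_m|>-C_m$ on $\overline B_m$, and put $\delta_m=\eta_m/C_m$. The compact set
\[
\{q\in\overline\CC\cap\partial B_0:\ h(q)\ge\eta_0,\ \min_{i\in I}h_i(q)=0\}
\]
consists of boundary points of type strictly contained in $I$. So it is covered by the open sets $\{\delta_m\log|P_m|<-1\}$, and hence by those with $m\le M$ for some $M$. By compactness there is $C$ such that $C\min_{i\in I}h_i\ge1$ on the part of $\overline\CC\cap\partial B_0\cap\{h\ge\eta_0\}$ outside these $M$ sets.

For $1\le m\le M$, define $g_m$ on $\CC\cap\overline B_0$ as $\max(\log|P_m|,-C_mv_m)$ in $B_m$, and as $\log|P_m|$ elsewhere. It is non-positive. It is subharmonic because the first term of the maximum is the larger one near $\CC\cap\partial B_m$. For $i\in I$ put
\[
g=h-Ch_i-\eta_0v_0+\sum_{m=1}^M\delta_mg_m .
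\]
At each point of $\CC\cap\partial B_0$, one of the subtracted or non-positive terms has absolute value at least $h$. So $g\le0$ there. Almost every limit $\nu^*(\zeta)\in\overline B_0$ has type $I$, so $h\to0$ along the corresponding radius. Lemma~\ref{lem:MP} gives $g\le0$. Finally, $\delta_mg_m\ge-\eta_mv_m$ on $\CC\cap\overline B_M$.
\end{proof}

\section{The derivative of $\Psi$ for connected Julia sets}\label{sec:derivative}
In this section $J_f$ is connected, and $\CC$ plays no role. Put $\psi(u)=\Psi(e(u))$ for $u\in\HH$. Define a $1$-periodic function $b$ by
\[
\psi'(u)=-2\pi\ii\,e(-u)\exp b(u),\qquad b(\ii\infty)=0 .
\]
Koebe's theorem gives
\begin{equation}\label{eq:bloch}
|b'(u)|\le C/\Im u .
\end{equation}
By Makarov's law of the iterated logarithm \cite[Chapter 8]{Pom}, $b(\theta+\ii r)=o(\log\frac1r)$ for almost every $\theta$. Differentiating $\psi(du)=f(\psi(u))$ gives
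\[
b(u)=\sum_{j\ge0}\phi(d^ju),\qquad \phi(u)=-\sum_{f'(c)=0}\log\bigl(e(u)(\psi(u)-c)\bigr)=\sum_{n\ge1}\phi_ne(nu),
\]
where critical points are counted with multiplicity. Each $1/(\Psi-c)$ is a normalized univalent function on $\D$. Milin's lemma on logarithmic coefficients \cite[Section 5.4]{Dur} therefore gives $\sum_{n\le N}n|\phi_n|^2=O(\log 2N)$. Hence
\begin{equation}\label{eq:sobolev}
\textstyle\sum_n n^{1/2}|\phi_n|^2<\infty .
\end{equation}
Set $\phi_t=0$ for non-integral $t>0$, and for all $t>0$ put
\[
b_t=\sum_{j\ge0}\phi_{t/d^j},\qquad \epsilon_t=\sum_{j\ge1}\phi_{td^j},\qquad \beta_t=b_t+\epsilon_t .
\]
Then $b=\sum_{n\ge1}b_ne(nu)$, $\beta_{dt}=\beta_t$, and $b_{td^k}\to\beta_t$ as $k\to\infty$. Also $\beta_t=0$ unless $t\in\Z[1/d]$. By \eqref{eq:sobolev}, the sequence $(\epsilon_{n/p})_{n\ge1}$ is square summable for each positive integer $p$.

\begin{lemma}\label{lem:beta}
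There is a positive integer $t$ with $\beta_t\ne0$.
\end{lemma}
\begin{proof}
Otherwise $b_n=-\epsilon_n$, so $b$ lies in the Hardy space $H^2$. Then $\dd\Psi/\dd(1/x)=\exp b$ has finite non-zero radial limits almost everywhere. Proposition~\ref{prop:criterion}, applied to $f$ and $z^d$, shows that $\Psi$ is algebraic. This contradicts \cite{BB}.
\end{proof}

\begin{proposition}\label{prop:diverge}
Let $p,q$ be positive integers and let $c\in\R$. Suppose that $(\psi(pu+c),\psi(qu))$ does not lie on a preperiodic curve. Then, with $u=\theta+\ii r$,
\[
\Bigl|\log\bigl|\psi'(pu+c)/\psi'(qu)\bigr|\Bigr|\longrightarrow\infty
\]
in measure on $\R/\Z$ as $r\to0$.
\end{proposition}
\begin{proof}
Let $B(u)=b(pu+c)-b(qu)$. Its Fourier coefficients are $B_n=b_{n/p}\,e(nc/p)-b_{n/q}$. If the conclusion fails, there are $r_k\to0$ and $C,\delta>0$ such that $|\Re B(\theta+\ii r_k)|\le C$ on sets of measure at least $\delta$.

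For $\gamma\in\Z[1/d]$, the difference $\sigma_\gamma=B(\cdot+\gamma)-B$ is a finite sum of differences of $\phi$, so it lies in $H^2$. By \eqref{eq:sobolev}, $\|\phi(\cdot+s)-\phi\|_2=O(|s|^{1/4})$. Thus the norms $\|\sigma_{d^{-k}}\|_2$ are bounded.

Let $\chi\ge0$ be a tent function on $\R$. Let $g$ be a weak limit in $L^2(\R/\Z\times\R)$ of the functions $\chi(s-\Re B(\theta+\ii r_k))$. Our assumption gives $g\ne0$. Since $\sigma_\gamma(\cdot+\ii r_k)\to\sigma_\gamma$ in $L^2$,
\[
g\bigl(\theta+\gamma,\ s+\Re\sigma_\gamma(\theta)\bigr)=g(\theta,s)\qquad(\gamma\in\Z[1/d]).
\]
The integral $\int g(\theta,s)^2\,\dd s$ is invariant under a dense group of rotations, so it is a positive constant. Let $m(\theta)$ be the least median of the measure $g(\theta,s)^2\,\dd s$. Then $\Re\sigma_\gamma=m(\cdot+\gamma)-m$. Hence $\Re\sigma_{d^{-k}}\to0$ in measure, and so in $L^1$ by the $L^2$ bound. It follows that $B_n(e(nd^{-k})-1)\to0$ uniformly in $n$. Fix $n$ and $l$ with $d^l>n$, and use the frequencies $nd^{k-l}$. We obtain $B_{nd^k}\to0$, that is,
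\begin{equation}\label{eq:betarel}
\beta_{n/p}\,e(nd^kc/p)\longrightarrow\beta_{n/q}\qquad(k\to\infty)\quad\text{for every }n\ge1.
\end{equation}

Take $n=pt$ with $t$ as in Lemma~\ref{lem:beta}. Then $e(td^kc)$ converges. Its limit is a repelling fixed point of $z^d$, so the sequence is eventually constant and $c\in\Q$. Choose $k_0$ such that $c'=d^{k_0}c$ satisfies $d^kc/p\equiv c'/p\pmod\Z$ for infinitely many $k$. Then \eqref{eq:betarel} gives $\beta_{n/p}\,e(nc'/p)=\beta_{n/q}$ for all $n$. So the Fourier coefficients of $b(pu+c')-b(qu)$ are $\epsilon_{n/q}-\epsilon_{n/p}\,e(nc'/p)$, and this function lies in $H^2$. By Proposition~\ref{prop:criterion}, $(\psi(pu+c'),\psi(qu))$ lies on a preperiodic curve. It is the image of the given curve under $F^{k_0}$, a contradiction.
\end{proof}

For $N$ holomorphic on $\HH$ with $|N(\tau)|\le C/\Im\tau$, and for $t>0$, put
\[
\widehat N(t)=\lim_{S\to\infty}\frac1S\int_0^SN(s+\ii r)\,e(-t(s+\ii r))\,\dd s
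\]
when the limit exists. By Cauchy's theorem, neither its existence nor its value depends on $r>0$.

\begin{lemma}\label{lem:spectrum}
There are functions $\mathcal T_l\ge0$ on $\R/\Z$, bounded in $L^2$, with the following property. If $l_k\to\infty$ and $\mathcal T_{l_k}(\theta)$ is bounded, then every locally uniform limit $N$ of the functions $\tau\mapsto d^{-l_k}b'(\theta+d^{-l_k}\tau)$ satisfies $|\widehat N(t)|=2\pi t|\beta_t|$ for all $t>0$.
\end{lemma}
\begin{proof}
Put
\[
\mathcal M_j(\theta)=\sup_{S>0}\frac1S\int_0^Sd^{-j}|\phi'(\theta+s+\ii d^{-j})|\,\dd s,\qquad \mathcal T_l(\theta)=\sum_{j=1}^ld^{j/8}\mathcal M_j(d^{l-j}\theta).
\]
By \eqref{eq:sobolev} and the maximal inequality, $\|\mathcal M_j\|_2=O(d^{-j/4})$. So $\|\mathcal T_l\|_2=O(1)$. For $J\le l$ we have
\[
d^{-l}b'(\theta+d^{-l}\tau)=d^{-J}b'(d^{l-J}\theta+d^{-J}\tau)+\sum_{j=J+1}^ld^{-j}\phi'(d^{l-j}\theta+d^{-j}\tau).
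\]
Pass to a subsequence along which $d^{l_k-J}\theta\to\theta_J$ in $\R/\Z$ for every $J$. Put $N_J(\tau)=d^{-J}b'(\theta_J+d^{-J}\tau)$. The mean of $|N-N_J|$ over $\ii+[0,S]$ is $O(d^{-J/8})$, uniformly in $S$. The function $N_J$ is periodic, with $|\widehat N_J(t)|=2\pi t|b_{td^J}|$. Let $J\to\infty$.
\end{proof}

\begin{proposition}\label{prop:indep}
Let $\SSS$ be a sawtooth domain over $E\subset\R$, and let $u_i\colon\SSS\to\HH$ be holomorphic for $i$ in a finite set $I$ of positive integers. Suppose that $u_i$ and $u_i'$ have limits $\theta_i(\xi)\in\R$ and $a_i(\xi)\in(0,\infty)$ at each $\xi\in E$, and that $(\psi(u_i))_{i\in I}$ is free. If
\[
c_0+\sum_{i\in I}c_i\,\psi'(u_i)=0
\]
for holomorphic functions $c_i$ with finite limits on $E$, then all the $c_i$ vanish identically.
\end{proposition}
\begin{proof}
Put $s_0=1$ and $s_i=\psi'(u_i)$, and suppose that some $c_i\not\equiv0$. Remove a null set from $E$, using Fact~\ref{fact:FP}(b), Lemma~\ref{lem:lowner}, Makarov's theorem and \eqref{eq:bloch}. We may then assume the following at every $\xi\in E$.
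\begin{enumerate}[(i)]
\item Each $c_i\not\equiv0$ has a non-zero limit.
\item If $a_i(\xi)/a_j(\xi)$ is rational, then $u_i'/u_j'$ is identically equal to it.
\item $\log|s_i(z)|=o(\log(1/\Im z))$ as $z\to\xi$ in any cone.
\end{enumerate}

Let $U=\sum_{i\ne j}\log(1+|s_i/s_j|^2)$, a subharmonic function. Let $\mathcal E_l(\xi)$ be the integral of $\Delta U$ over the disk $D(\xi+\ii d^{-l},d^{-l}/2)$. Write $t=\Im z$. By Egorov's theorem we can shrink $E$ to a compact set such that $\{\operatorname{dist}(\Re z,E)<4t,\ t<t_0\}$ lies in $\SSS$ and (iii) holds uniformly there. For small $r$, choose a smooth cut-off $\chi\ge0$ supported in this region and in $\{t>r/2\}$. We take it equal to $1$ where $\operatorname{dist}(\Re z,E)\le2t$ and $r\le t\le t_0/2$, and with $t|\nabla\chi|+t^2|\nabla^2\chi|=O(1)$. Then $\Delta(t\chi)=O(1/t)$. On each vertical line, the support of $\Delta(t\chi)$ has bounded measure for $\dd t/t$. Therefore
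\[
\int t\chi\,\Delta U=\int U\,\Delta(t\chi)=o(\log(1/r)).
\]
By Fubini's theorem, $\sum_{l_0\le l\le l_1}\int_E\mathcal E_l=o(l_1)$ as $l_1\to\infty$. So there is a sequence $l_k\to\infty$ with $\mathcal E_{l_k}\to0$ almost everywhere on $E$.

Suppose $i,j\in I$ are distinct and $u_i'/u_j'$ is a rational constant $p/q$. Then $u_i=pu+c$ and $u_j=qu$, with $c$ real. Apply Proposition~\ref{prop:diverge}, Lemma~\ref{lem:lowner} and \eqref{eq:bloch}, and pass to a subsequence. We obtain, for all such pairs and almost every $\xi\in E$,
\begin{equation}\label{eq:apart}
\bigl|\log|s_i/s_j|\bigr|(\xi+\ii d^{-l_k})\longrightarrow\infty .
\end{equation}
By Lemma~\ref{lem:lowner}, the functions $\mathcal T_{l_k}\circ\theta_i$ are bounded in measure on $E$. Hence we can fix $\xi\in E$ and a further subsequence along which $\mathcal E_{l_k}(\xi)\to0$, \eqref{eq:apart} holds, and all $\mathcal T_{l_k}(\theta_i(\xi))$ are bounded. We may also assume that the limits $N_i$ of Lemma~\ref{lem:spectrum} exist at the points $\theta_i(\xi)$. The logarithmic derivative of $\tau\mapsto s_i(\xi+d^{-l_k}\tau)$ then tends to $a_iN_i(a_i\tau)$, where $a_i=a_i(\xi)$. By Lemmas~\ref{lem:beta} and~\ref{lem:spectrum}, the frequencies at which this limit has non-zero mean form a non-empty subset of $a_i\Z[1/d]$.

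By (i), the two largest terms of the relation are comparable at $\xi+\ii d^{-l_k}$. So there are $i\ne j$ in $I\cup\{0\}$ such that $(s_i/s_j)(\xi+d^{-l_k}\tau)$ converges, along a subsequence, to a zero-free holomorphic function on $\HH$. This function is constant because $\mathcal E_{l_k}(\xi)\to0$. Neither index is $0$, since no $N_i$ vanishes identically. Hence $a_iN_i(a_i\tau)=a_jN_j(a_j\tau)$, and comparing frequencies gives $a_i/a_j\in\Q$. By (ii), this contradicts \eqref{eq:apart}.
\end{proof}

\section{Proof of Theorem~\ref{thm:horizontal} for connected Julia sets}\label{sec:connected}
Assume that $J_f$ is connected, so that $\CC\subset\Gamma_n$ and $h_i=-\log|x_i|$. We construct a relation forbidden by Proposition~\ref{prop:indep}.

\subsection{Barriers}
Put $\Lambda(x)=(x,\Psi(x)-1/x)=\sum_k\lambda_kx^k$. This map is bounded on $\D$, and $\sum k|\lambda_k|^2<\infty$ by the area theorem. The function
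\[
\mathcal G(x)=\frac1{2\pi}\int_{|t|=1}\frac{|\Lambda(t)-\Lambda(x)|^2}{|t-x|^2}\,|\dd t|
\]
is subharmonic on $\D$. By Parseval's identity its means on circles about $0$ are at most $\sum k|\lambda_k|^2$. So it has a positive harmonic majorant $\mathcal P_0$. Put $\mathcal P=\sum_{i\in I}\mathcal P_0(x_i)$.

The function $\mathcal P\circ\nu$ has finite limits almost everywhere. Choose $M_0$ and a set $E_0\subset\partial\D$ of positive measure on which this limit is less than $M_0$ and $\nu^*$ is generic of type $I$. Choose $p\in\nu^*(E_0)$ such that each neighborhood of $p$ contains $\nu^*(\zeta)$ for a subset of $E_0$ of positive measure.

Put $\Lambda_i=(x_i,y_i-1/x_i)$. Up to a change of coordinates in the target, $\Pi$ is the map $((\Lambda_i)_{i\in I},(\ell_j)_{j\notin I})$, and $\ell_j=0$ on $\CC$ for $j\notin I$. Let $B_m$ be the preimage of the product of the balls of radius $\rho_m$ about the components of $\Pi(p)$. Here $\rho_m$ decreases fast enough for Proposition~\ref{prop:harnack} to apply. Let $v_{i,m}$ be the Poisson integral of the boundary values of the bounded subharmonic function
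\[
\chi_{i,m}=\bigl(2\rho_m^{-1}|\Lambda-\Lambda_i(p)|-1\bigr)^+ .
\]
Put $v_m=\sum_{i\in I}v_{i,m}(x_i)$. Since $v_{i,m}\ge\chi_{i,m}$, we have $v_m\ge1$ on $\CC\cap\partial B_m$. If $|\Lambda(x)-\Lambda_i(p)|\le\rho_m/4$, then $\chi_{i,m}(t)\le8\rho_m^{-2}|\Lambda(t)-\Lambda(x)|^2$ for all $t$. So $v_{i,m}(x)\le8\rho_m^{-2}(1-|x|^2)\mathcal G(x)$, and
\begin{equation}\label{eq:barrier}
v_m\le16\rho_m^{-2}\,\mathcal Ph\qquad\text{wherever }\max_{i\in I}|\Lambda_i-\Lambda_i(p)|\le\rho_m/4 .
\end{equation}

Apply Proposition~\ref{prop:harnack} with $\eta_m=2^{-m-7}\rho_m^2/M_0$, obtaining $M$ and $C$. On $B_0$ choose branches $u_i=(2\pi\ii)^{-1}\log x_i$ for $i\in I$. Each $v_{i,m}$ has a conjugate on $\D$, so there is a holomorphic function $\varphi$ on $\CC\cap B_0$ with
\[
\Im\varphi=\tfrac12h-\sum_{m=0}^M\eta_mv_m .
\]
On $\CC\cap\overline B_M$, Proposition~\ref{prop:harnack} gives
\begin{equation}\label{eq:upper}
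\Im\varphi\ge0\ \Longrightarrow\ \Im\varphi\le\tfrac12h\le C\min_{i\in I}h_i .
\end{equation}
Call a point of $\CC\cap B_M$ \emph{good} if $\mathcal P<M_0$ and $\max_{i\in I}|\Lambda_i-\Lambda_i(p)|<\rho_M/4$ there. By \eqref{eq:barrier}, $\Im\varphi\ge h/4$ at good points.

\subsection{Angular derivatives}
\begin{proposition}\label{prop:angular}
There are a sawtooth domain $\SSS\subset\HH$ over a set $E$ and a holomorphic map $q\colon\SSS\to\CC\cap B_M$ with the following property. At each point of $E$, the map $q$ has a limit in $B_M$, and for $i\in I$ the function $u_i\circ q$ has a real limit while $(u_i\circ q)'$ has a finite positive limit.
\end{proposition}
\begin{proof}
Let $w$ be the bounded holomorphic map on $\CC\cap B_M$ whose components are $x$, $y$, and a function of modulus $\exp(-\mathcal P)$. Goodness is an open condition on the value of $w$. By the choice of $p$, there is a compact set $E_1\subset E_0$ of positive measure on which $w\circ\nu$ has limits that satisfy this condition and have $h=0$. We may assume that $\varphi\circ\nu$ has limits on $E_1$ too, and that they depend continuously on the point. These limits are real, and $\Im\varphi\circ\nu>0$ in truncated cones at the points of $E_1$. By Lemma~\ref{lem:lowner}, the limits form a set $X\subset\R$ of positive measure.

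The function $\varphi$ is a sum of holomorphic functions of the $u_i$, and $\Im\varphi$ is the restriction of a harmonic function on the connected curve $\CC$. So $\varphi$ is nowhere locally constant. By \eqref{eq:upper}, the set
\[
\{q\in\CC\cap\overline B_M:\ \Im\varphi(q)\ge0,\ h(q)\ge\epsilon\}
\]
is compact for each $\epsilon>0$. On $\CC\cap\partial B_M$, the inequality $\Im\varphi\ge0$ forces $h\ge2\eta_M$. Thus Lemma~\ref{lem:trim} applies with $O=\CC\cap B_M$ and $U=\HH$. We obtain $O'$ and a disk $\Delta$, with $\Delta\cap X$ of positive measure, such that $\varphi|_{O'}$ is a finite branched covering over $\Delta^+$.

By Lemma~\ref{lem:disc} and Fact~\ref{fact:FP}, almost every point of $\Delta\cap X$ has a truncated cone free of branch values. So the covering is trivial over a sawtooth domain $\SSS$ over a subset of $X$. Let $q_1,\dots,q_N$ be its sections. Each $w\circ q_s$ has limits almost everywhere. Let $\xi$ be a point where they all exist. Choose $\zeta\in E_1$ at which $\varphi\circ\nu\to\xi$, and let $w^*$ be the limit of $w\circ\nu$ at $\zeta$. For any linear form $\lambda$, the product of $\lambda(w-w^*)$ over the fibers of the covering is bounded and holomorphic on $\Delta^+$. It tends to $0$ along the path $\varphi(\nu(r\zeta))$, so it has non-tangential limit $0$ at $\xi$. Taking $\lambda$ general shows that some $w\circ q_s$ has limit $w^*$ at $\xi$.

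Hence for one section $q$ and a set $E$ of positive measure, $q(z)$ is good and $h(q(z))\to0$ as $z$ tends to a point of $E$ in any cone. There \eqref{eq:upper} and $\Im\varphi\ge h/4$ give $\Im u_i(q(z))\asymp\Im z$. By the Schwarz lemma $(u_i\circ q)'$ is bounded in truncated cones, so it has a limit almost everywhere on $E$. The limit is positive because $\Im u_i(q(z))\asymp\Im z$ in cones of every aperture.
\end{proof}

\subsection{The linear relation}
Let $W$ be the smallest analytic subset of $B_0$ containing $q(\SSS)$. It is irreducible, and $\ell_j=0$ on it for $j\notin I$. So $\dim W\le|I|$ by Lemma~\ref{lem:fibers}(b). Since $\Pi$ is proper, the image of $W$ under $(\Lambda_i)_{i\in I}$ is an analytic subset of a product of balls, of dimension at most $|I|$. It cannot contain all the points of that product whose $x$-coordinates lie in $x_I(q(\SSS))$, as these form a set of dimension $|I|+1$.

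By Cartan's theorem, there is a holomorphic function $\Theta(x_I,y_I)$ on the product that vanishes along $q$, while some derivative of $\Theta$ in the variables $y_I$ does not. Replacing $\Theta$ by a derivative, we may assume that some $\partial\Theta/\partial y_i$ does not vanish identically along $q$. Now differentiate $\Theta=0$ along $q$, using $y_i=\psi(u_i)$. The result is a non-trivial relation
\[
c_0+\sum_{i\in I}c_i\,\psi'(u_i\circ q)=0,\qquad c_i=(u_i\circ q)'\,\frac{\partial\Theta}{\partial y_i},\qquad c_0=\sum_{i\in I}2\pi\ii\,x_i\,(u_i\circ q)'\,\frac{\partial\Theta}{\partial x_i}.
\]
By Proposition~\ref{prop:angular} its coefficients have finite limits on $E$. This contradicts Proposition~\ref{prop:indep}, and proves Theorem~\ref{thm:horizontal} when $J_f$ is connected. \qed

\section{Proof of Theorem~\ref{thm:horizontal} for disconnected Julia sets}\label{sec:disconnected}
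Assume that $J_f$ is disconnected. By Lemma~\ref{lem:lowner} and the remark after Fact~\ref{fact:QY}, for almost every $\zeta$ with $\nu^*(\zeta)$ of type $I$, each $y_i(\nu^*(\zeta))$ with $i\in I$ is a component of $K$. Fix a generic $p\in\partial\CC$ of type $I$ with this property. Let $D_i(\epsilon)$ be the component of $\{G<\epsilon\}$ containing $y_i(p)$. These disks shrink to $y_i(p)$ as $\epsilon\to0$. Let $B_m$ be the preimage under $\Pi$ of
\[
\prod_{i\in I}D_i(\epsilon_m)\times\{|L|<\rho_m\},
\]
where $\epsilon_m$ and $\rho_m$ tend to $0$ fast enough for Proposition~\ref{prop:harnack} to apply.

\subsection{Finite coverings}
\begin{lemma}\label{lem:comparable}
There is $C$ such that $h\le Ch_i$ on $\CC$ near $p$, for all $i\in I$.
\end{lemma}
\begin{proof}
For $q\in\CC$ near $p$, consider the harmonic function
\[
v_m=\frac h{\epsilon_m}+\frac4{\rho_m^2}\Bigl(C_0h-\Re\sum_k\bigl(L_k-\ii\Im L_k(q)\bigr)^2\Bigr)\ \ge\ \frac h{\epsilon_m}+\frac4{\rho_m^2}\,|L-\ii\Im L(q)|^2 .
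\]
If $|L(q)|<\rho_m/2$, then $v_m\ge1$ on $\CC\cap\partial B_m$. Also $v_m(q)\le A_mh(q)$, where $A_m=\epsilon_m^{-1}+4C_0\rho_m^{-2}$. Apply Proposition~\ref{prop:harnack} with $\eta_m=2^{-m-2}/A_m$. The resulting constants do not depend on $q$, and we evaluate the inequality at $q$.
\end{proof}

In particular, all boundary points near $p$ have type $I$. The sum of squares in the next proof is borrowed from the reflection principle for analytic curves \cite{Ale}.

\begin{lemma}\label{lem:clopen}
The point $p$ has arbitrarily small neighborhoods $B$ with $\partial B\cap\partial\CC=\emptyset$.
\end{lemma}
\begin{proof}
Fix $m\geq 1$ so large that Lemma~\ref{lem:comparable} holds on $\overline B_m$. It suffices to show that the component of $p$ in the compact set $\partial\CC\cap\overline B_m$ is a point. Otherwise there is a non-degenerate continuum $X\subset\partial\CC\cap B_m$ containing $p$. The functions $y_i$, $i\in I$, are constant on $X$, since they map it into $K$. So $L$ is non-constant on $X$ by Lemma~\ref{lem:finite}. It is purely imaginary there by \eqref{eq:L}.

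The forms in \eqref{eq:L} are defined on all of $\CC$. Suppose first that they all vanish. Then $L$ is locally constant on $\CC\cap B_0$. Each component of $\CC\cap B_m$ either is all of $\CC$ or has a boundary point in the compact set $\CC\cap\overline B_m\cap\{h\ge\epsilon_m\}$. So $L$ takes finitely many values on $\CC\cap B_m$, hence on $X$. This is impossible.

Thus some $L_k$ is nowhere locally constant on $\CC\cap B_0$. For general weights $\lambda_k\in[1,2]$, the same holds for $\varphi=-\sum\lambda_kL_k^2$. On $\partial\CC\cap\overline B_m$, the function $\varphi$ is real and at least $|L|^2$. On $\partial\CC\cap\partial B_m$ we have $|L|=\rho_m$. So Lemma~\ref{lem:trim} applies with $O=\CC\cap B_m$ and $U=D(0,\rho_m^2/2)$. As $\varphi(X)$ contains an interval $[0,\delta]$ with $\delta>0$, we obtain $O'$ and a disk $\Delta\Subset U$ with $\Delta\cap\R\subset\varphi(X)$. Let $N^\pm$ be the product of $y_1-y_1(p)$ over the fibers of $\varphi|_{O'}$ above $\Delta^\pm$. These are bounded zero-free holomorphic functions.

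Let $\xi\in\Delta\cap\R$. Choose points $q_j\in O'$ tending to a point of $X$ over $\xi$, with $\varphi(q_j)$ in one half-disk, say $\Delta^+$. For small $\tau>0$, lift from $q_j$ the vertical segment from $\varphi(q_j)$ up to height $\tau$. The endpoints of the lifts stay in a compact subset of $\CC$. So for all small $\epsilon$ and large $j$, the lifts meet the compact subset of $\CC\cap\overline B_m$ where $y_1\in\partial D_1(\epsilon)$. In the limit we find $q\in O'$ with $\varphi(q)\in\xi+\ii[0,\tau]$ and $y_1(q)\in\partial D_1(\epsilon)$. As $\varphi$ is open, a nearby point has $\varphi\in\xi+\ii(0,2\tau)$. Letting $\epsilon\to0$ and then $\tau\to0$ gives $\liminf_{s\downarrow0}|N^+(\xi+\ii s)|=0$.

Hence one of $N^\pm$ has $0$ as a vertical cluster value on a set of positive measure. This contradicts Fact~\ref{fact:FP}.
\end{proof}

Fix such a neighborhood $B\Subset B_0$ on whose closure Lemma~\ref{lem:comparable} holds. Choose $\epsilon_*>0$ smaller than all values of the $h_i$, $i\in I$, on the compact set $\CC\cap\partial B$. For $i\in I$ and $\epsilon\le\epsilon_*$, the map
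\[
y_i\colon\CC\cap B\cap\{h_i<\epsilon\}\longrightarrow\{0<G<\epsilon\}
\]
is proper. So each component of its source is a finite branched covering of $D\setminus K$, for some component $D$ of $\{G<\epsilon\}$. For $i=1$ we call these components \emph{pieces}. By Lemma~\ref{lem:support}, we can fix a piece $Y$, with $\epsilon<\epsilon_*/(2C)$, that contains the tails of the paths $\nu(r\zeta)$ for a set of $\zeta$ of positive measure with $\nu^*(\zeta)\in B$. Write $y_1(Y)=D\setminus K$.

\subsection{Matching the critical points of the Green function}
Let $\pi\colon\D\to D\setminus K$ be the universal covering. For $z\in\D$ define the integer $k(z)$ by $1\le d^{k(z)}G(\pi(z))<d$. Fix a critical point $c\in\Omega$.

\begin{lemma}\label{lem:zeros}
There is $C_1$ with the following property. If $k=k(z)$ is large, there are points $z^1,\dots,z^d$ within hyperbolic distance $C_1$ of $z$ such that
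\[
f^k(\pi(z^s))=c,\qquad\int_{z^1}^{z^s}\pi^*\omega=2\pi\ii(s-1)d^{-k}.
\]
\end{lemma}
\begin{proof}
Join $f^k(\pi(z))$ to $c$ in $\Omega$, and then run $d-1$ times around a fixed loop at $c$ on which $\omega$ has period $2\pi\ii$. The postcritical set is discrete in $\Omega$. By compactness of $\{1\le G\le d\}$, we can therefore choose this path to be a chain of boundedly many arcs of the following kind. Each lies in a disk $\Delta$ from a fixed finite family, where the doubled disk $2\Delta\Subset\Omega$ contains no postcritical point except possibly its center.

An escaping orbit meets each critical point at most once. So on each component of $f^{-k}(2\Delta)$, the map $f^k$ is conformally a power map of bounded degree. Lift the path by $f^k$, starting at $\pi(z)$, and then by $\pi$. For large $k$ the components it meets are disks in $D\setminus K$. By the Schwarz lemma, each lifted arc has bounded hyperbolic diameter.
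\end{proof}

\begin{proposition}\label{prop:torsion}
There are positive integers $a_i$, $i\in I$, such that $a_i^{-1}y_i^*\omega$ is independent of $i\in I$ on $\CC$. Moreover, near each point of $Y$ and for all large $k$, the map $F^k(y_I)$ takes its values in a curve
\begin{equation}\label{eq:gamma}
\gamma(t)=\bigl(\Psi(\zeta_it^{a_i})\bigr)_{i\in I},
\end{equation}
where the $\zeta_i$ are roots of unity.
\end{proposition}
\begin{proof}
Fix $j\in I$ and put $\kappa=h_j/h_1$, so that $C^{-1}\le\kappa\le C$.

\textbf{Step 1.} Let $\sigma$ be the image under $y_1$ of the following measure on $Y$: the Dirichlet energy $|\nabla\kappa|^2\,\dd A$, plus a unit mass at each zero of $\dd y_1$ or $\dd y_j$. We claim that $\int G\,\dd\sigma<\infty$.

For the point masses, apply Lemma~\ref{lem:disc} to the coverings $y_1$ and $y_j$ at level $\epsilon_*$. The zeros of a bounded holomorphic function satisfy the Blaschke condition for the Green function of the base. Near $K$, that Green function is comparable to $G$ by the maximum principle. For the energy, note that $\Delta(h_j^2/h_1)=2h_1|\nabla\kappa|^2$. The sum of $h_j^2/h_1$ over the fibers of $y_1$, at level $\epsilon_*$, is subharmonic and $O(G)$. So it extends by zero to a subharmonic function across $K$, and its Riesz mass is locally finite. This proves the claim.

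The bounded harmonic function $G\circ\pi$ is non-constant, so it has limit $0$ on a set $E\subset\partial\D$ of positive measure. Let $\widetilde\sigma$ be the lift of $\sigma$ to $\D$. The Green function of $D\setminus K$ with pole $\pi(0)$ is the sum of $\log(1/|z|)$ over the fibers of $\pi$. Hence $\int(1-|z|)\,\dd\widetilde\sigma$ is finite over the set where $G\circ\pi$ is small. By Fubini's theorem, at almost every point of $E$ the $\widetilde\sigma$-mass of each cone tends to $0$ as it is truncated toward its vertex. After shrinking $E$, we get a sawtooth domain $\SSS$ over $E$ and a map $q\colon\SSS\to Y$ with $y_1\circ q=\pi$, such that $y_j\circ q$ has no critical point. We now regard all functions as defined on $\SSS$, and write $\omega_i$ for the pullback of $y_i^*\omega$.

\textbf{Step 2.} Let $z$ tend to $\zeta\in E$ in a cone, and put $k=k(z)$. Move $z$ to $0$ by an automorphism of $\D$. Along a subsequence, $d^kh_1$ and $d^kh_j$ converge to positive harmonic functions. Their ratio has zero energy, so it is a constant $a$. Thus $d^k\omega_1$ and $d^k\omega_j$ converge to forms $\omega_\infty$ and $a\omega_\infty$. By Lemma~\ref{lem:zeros}, $\omega_\infty\ne0$, and $\omega_1$ vanishes at $z^1,\dots,z^d$. By Hurwitz's theorem, $\omega_j$ vanishes at points $\tilde z^s$ at hyperbolic distance $o(1)$ from $z^s$. Since $y_j$ is unramified, some iterate $f^{k'}(y_j(\tilde z^s))$ is a critical point in $\Omega$. As $h_j\asymp h_1$, the difference $k'-k$ is bounded.

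By Harnack's inequality, there is a constant $k_1$ such that
\[
X_i=\Phi(f^{k+k_1}(y_i))\qquad(i=1,j)
\]
is defined on the ball of radius $C_1+1$ about $z$. We take $k_1$ larger than the bound for $|k'-k|$. Then $X_1(z^s)=\Phi(f^{k_1}(c))$. The values $X_j(\tilde z^s)$ lie in a fixed finite set $\mathcal F'$, consisting of values of $\Phi$ on the escaping critical orbits. This set contains at most $d-1$ numbers of any given modulus. On the other hand,
\[
X_j(\tilde z^s)/X_j(\tilde z^1)\longrightarrow e\bigl(a(s-1)d^{k_1}\bigr)\qquad(s=1,\dots,d).
\]
Two of these $d$ limits must coincide, so $a\in\Q$. The cluster set of $\kappa$ in a cone is connected. Therefore $\kappa$ has a rational limit at $\zeta$. Shrinking $E$, we may assume this limit is a fixed fraction $a'/a''$ of positive integers.

\textbf{Step 3.} Put $\Xi_k=X_j^{a''}/X_1^{a'}$. Then $\Xi_{k+1}=\Xi_k^d$ and $\dd\log\Xi_k=d^{k+k_1}(a''\omega_j-a'\omega_1)$. By Step 2, as $z$ tends to a point of $E$ in a cone, $\Xi_{k(z)}(z)$ lies within $o(1)$ of a fixed finite set $\mathcal F\subset\C^*$. Let $\lambda(z)$ be the nearest point of $\mathcal F$, and use the principal logarithm to define
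\[
g(z)=d^{-k(z)}\log\bigl(\Xi_{k(z)}(z)/\lambda(z)\bigr).
\]
Near the vertex, $\lambda$ is locally constant where $k(z)$ is. It changes to $\lambda^d$ when $k(z)$ increases by one, because $\mathcal F$ is finite. So $g$ is holomorphic in truncated cones, and it has limit $0$ on $E$. By Fact~\ref{fact:FP}(b), it vanishes on a sawtooth domain.

Hence $a''y_j^*\omega=a'y_1^*\omega$ on $\CC$. Moreover, for all large $k$ the function $\Xi_k$ is a constant $\lambda_k\in\mathcal F$ on a suitable open set, with $\lambda_{k+1}=\lambda_k^d$. These constants are therefore roots of unity. The identity $\Xi_k=\lambda_k$ continues along any given path in $Y$ once $k$ is large. As $j\in I$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Reduction to two coordinates}
Let $W$ be the smallest analytic subset of $B_0$ containing $Y$. We first show that
\begin{equation}\label{eq:dimW}
L\text{ is constant on }W,\qquad\dim W<|I| .
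\end{equation}
Let $\mathbf a\in\Z^n$ have entries $a_i$ for $i\in I$ and $0$ elsewhere. Consider a closed level curve of $h_1$ in $Y$ at a regular level. The form $y_1^*\omega$ has a non-zero period on it, and $\ell$ is single-valued. So the period of $\alpha$ is a non-zero multiple of $\mathbf a$, and $\mathbf a\in\ft$. By \eqref{eq:L}, $L$ is constant on $Y$ and hence on $W$. Thus $\ell-\ell(q_0)\in\ft$ on $W$, for $q_0\in Y$. The map
\[
(w,s)\longmapsto\bigl(\exp(s\mathbf a-\ell(w)+\ell(q_0))\,x(w),\ y(w)\bigr)
\]
locally embeds $W\times\C$ in $V^\circ$, and $\alpha_j=0$ on its image for $j\notin I$. Lemma~\ref{lem:fibers}(b) now gives \eqref{eq:dimW}.

For large $k$, the set $\mathbb B=\{G<d^k\epsilon_0\}$ is a topological disk, and $f^k\colon D_i(\epsilon_0)\to\mathbb B$ is proper. By \eqref{eq:dimW} and the properness of $\Pi$, the set $F^k(y_I(W))$ is a proper analytic subset of $\mathbb B^I$. It contains an open part of a curve $\gamma$ as in \eqref{eq:gamma}. So it contains $\gamma(\mathcal A)$, where $\mathcal A$ is the annulus of all $t$ with $|t|^{a_i}<R$ for $i\in I$ and $\gamma(t)\in\mathbb B^I$.

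Let $\mathcal K$ be the field of meromorphic functions on $\mathcal A$ that are algebraic over the ring $\{g\circ\gamma:g\in\mathcal O(\mathbb B^I)\}$. Put $s_i=t\gamma_i'(t)$. Choose a non-zero $\Theta\in\mathcal O(\mathbb B^I)$ vanishing on $\gamma(\mathcal A)$. After replacing it by a derivative, we may assume that its gradient does not vanish identically there. Differentiating along $\gamma$ shows that the $s_i$ are linearly dependent over $\mathcal K$.

Let $\zeta^{d^l}=1$, so that $F^l\gamma(\zeta t)=F^l\gamma(t)$. The map $F^l$ is a finite branched covering of $\mathbb B^I$ onto its image. So each $g\in\mathcal O(\mathbb B^I)$ satisfies a monic equation whose coefficients factor through $F^l$. Consequently the rotation $t\mapsto\zeta t$ preserves $\mathcal K$. Furthermore,
\[
\frac{s_i(\zeta t)}{s_i(t)}=\frac{(f^l)'(\gamma_i(t))}{(f^l)'(\gamma_i(\zeta t))}\in\mathcal K .
\]
Take a relation $\sum c_is_i=0$ over $\mathcal K$ with minimal support, and two distinct indices $i,j$ in that support. Rotating gives another relation with the same support, which must be proportional to the first. So $c_is_i/(c_js_j)$ is invariant under all these rotations, and is constant. Therefore $s_i/s_j\in\mathcal K$.

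Pulling back by $F^k$, we see that $Q=\dd y_i/\dd y_j$ satisfies on $Y$ an equation
\begin{equation}\label{eq:Qalg}
\sum_{r=0}^NA_r(y_I)\,Q^r=0 .
\end{equation}
Here the $A_r$ are holomorphic on $\prod_{i'\in I}D_{i'}(\epsilon_0)$, and $A_0A_N\not\equiv0$ on $Y$. By the choice of $Y$ and Fact~\ref{fact:FP}(b), some radius with tail in $Y$ has a limit $p'$ with the following properties: $A_0A_N\neq0$ at $y_I(p')$, and every coordinate of $y_I(p')$ is a component of $K$. By Lemma~\ref{lem:comparable}, a sufficiently small piece $Y'\subset Y$ containing the tail of this radius is mapped by $y_I$ into a small neighborhood of $y_I(p')$. So $A_0A_N$ is bounded away from zero on $Y'$.

Choose a short arc of a level curve of $h_1$ in $Y'$. For large $l$, the map $F^l(y_I)$ sends it onto an arc $\tilde\gamma(r_0e(\theta))$, where $\theta$ ranges over an interval and $\tilde\gamma$ has the form \eqref{eq:gamma}. For almost every such $\theta$, the continuation of $\tilde\gamma$ along $re(\theta)$, $r\ge r_0$, lifts to a descending gradient line of $h_1$ in $Y'$. Also, all its coordinates land, at points that are not critical values of $f^l$. Along the lift $y_I$ converges, so $Q$ has a finite non-zero limit by \eqref{eq:Qalg}. The same then holds for
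\[
\dd\tilde\gamma_i/\dd\tilde\gamma_j=Q\cdot(f^l)'(y_i)/(f^l)'(y_j).
\]
By Proposition~\ref{prop:criterion}, $F^l(y_i,y_j)$ lies on a preperiodic curve. Hence so does $(y_i,y_j)$. This contradicts freeness and completes the proof of Theorem~\ref{thm:horizontal}. \qed

\section{Proof of Theorem~\ref{thm:main} and Corollaries~\ref{cor:ALW} and~\ref{cor:bialg}}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $Z$ is not a point. Choose a maximal set $I$ such that $y_I$ is free on $Z$. For $j\notin I$, either $y_j$ is constant, or $(y_{i(j)},y_j)$ lies on a preperiodic curve $C_j$, neither horizontal nor vertical, for some $i(j)\in I$. Thus $\pi_I$ is an embedding near a general point of $Z$. Theorem~\ref{thm:horizontal} gives $\dim\zar Z\ge\dim Z+|I|$.

These $n-|I|$ conditions define a variety with finite fibers over $\C^I$, so it has pure dimension $|I|$. Let $S$ be a component containing $y(Z)$, and let $S'$ be its projection to the non-constant coordinates. Then $F^k(S')$ is a component of the variety defined in the same way by the curves $F^k(C_j)$. Only finitely many such varieties occur as $k$ varies. So $S'$ is preperiodic, and $S$ is $f$-special.
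\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:ALW} and~\ref{cor:bialg}]
Let $Z$ be the graph of $\Psi_f$ over the regular part of $X$, and let $Y=\zar{\Psi_f(X)}$. Theorem~\ref{thm:main} gives an irreducible $f$-special variety $S\supset Y$ with
\[
\dim X+\dim S\le\dim\zar Z\le\dim X+\dim Y .
\]
Hence $Y=S$, which proves Corollary~\ref{cor:ALW}. Corollary~\ref{cor:bialg} follows, because $\dim Y\ge\dim X$, with equality exactly when $X$ is $f$-bialgebraic.
\end{proof}

\end{document}
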